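\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,amsfonts}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\reach}{\rightsquigarrow}

\begin{document}

\title{\textbf{Small-Time Global Exact Controllability of a Parabolic System of Chemotaxis}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the parabolic-parabolic Keller-Segel system, with a single bounded
control acting on the cell density in an arbitrary open set, is globally exactly
controllable to trajectories in every positive time and in every space dimension.
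No smallness is assumed, so that blow-up can always be prevented. The domain is
first emptied by a large chemical field which is subharmonic outside the control
region. It is then refilled by rapidly oscillating chemical fields, which carry
cells over a fixed distance before diffusion destroys them.

\vspace{0.3cm}

\textbf{Keywords:}~global exact controllability, chemotaxis system, return method,
blow-up.

\vspace{0.3cm}

\textbf{AMS subject classifications:}~93B05, 93C20, 35K51, 92C17.
\end{abstract}

\section{Introduction and main results}

Fix $N\geq1$, a bounded connected open set $\Omega\subset\R^N$ with $C^\infty$
boundary, a nonempty open set $\omega\subset\Omega$ and a time $T>0$. Put
$Q=\Omega\times(0,T)$ and $\Sigma=\partial\Omega\times(0,T)$. The norms of
$L^p(\Omega)$ and $W^{1,\infty}(\Omega)$ are written $|\cdot|_p$ and
$|\cdot|_{1,\infty}$. We work with the spaces
\begin{gather*}
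X=L^\infty(\Omega)\times W^{1,\infty}(\Omega),\\
V^1(Q)=L^2(0,T;H^1(\Omega))\cap H^1(0,T;H^1(\Omega)^*),\\
V^2(Q)=L^2(0,T;H^2(\Omega))\cap H^1(0,T;L^2(\Omega)).
\end{gather*}

The object of this paper is the control system
\begin{equation}\label{e}
\begin{cases}
\partial_tu=\nabla\cdot(\nabla u-\chi u\nabla v)+\mathbf 1_\omega f&\text{in }Q,\\
\partial_tv=\Delta v-\gamma v+\delta u&\text{in }Q,\\
\partial_\nu u=\partial_\nu v=0&\text{on }\Sigma,\\
u(\cdot,0)=u_0,\quad v(\cdot,0)=v_0&\text{in }\Omega.
\end{cases}
\end{equation}
Here $\chi,\gamma,\delta$ are positive constants, $\nu$ is the outer normal,
$(u_0,v_0)\in X$, and $f\in L^\infty(Q)$ is the control. A \textit{solution} on
$[0,T]$ is a pair $(u,v)\in V^1(Q)\times V^2(Q)$ which satisfies \eqref{e} in the
weak sense and for which $u$, $v$ and $\nabla v$ are bounded in $Q$. A
\textit{trajectory} is a solution $(\bar u,\bar v)$ with $f=0$, issued from any
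initial value in $X$.

For $f=0$, \eqref{e} is the model of Keller and Segel \cite{KS} for a cell
density $u$ and the concentration $v$ of an attractant produced by the cells;
see the survey \cite{Ho}. When $N\geq2$, its solutions may blow up in finite time
\cite{HV,Wi}. It is therefore natural to ask whether a control confined to
$\omega$ can stop a collapse which takes place far from $\omega$, and which
states can be reached afterwards. We call \eqref{e} \textit{globally exactly
controllable to trajectories at time $T$} if, for every $(u_0,v_0)\in X$ and every
trajectory $(\bar u,\bar v)$, some control produces a solution on $[0,T]$ with
\begin{equation}\label{goal}
u(\cdot,T)=\bar u(\cdot,T),\qquad v(\cdot,T)=\bar v(\cdot,T).
\end{equation}

\begin{remark}\label{rem-sign}
As in \cite{GZ}, no sign is imposed on the state in this definition. This cannot
be avoided. If $u\geq0$ in $Q$, the second equation gives
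$\int_\Omega v(\cdot,T)\geq e^{-\gamma T}\int_\Omega v_0$. Hence no trajectory can
be reached with $u\geq0$ once $\int_\Omega v_0$ is large enough.
\end{remark}

The controllability of \eqref{e} was first studied by Guo and Zhang \cite{GZ}.
They obtained \eqref{goal} for initial values within distance
$e^{-c_1(1+T+1/T)}$ of that of the trajectory; the precise statement is recalled
in Section~2. They also treated positive trajectories with positive states
\cite{GZ16} and a parabolic-elliptic system \cite{GZ14}. Chaves-Silva and Guerrero
considered controls in the chemical equation near spatially constant states,
without and with a fluid \cite{CG15,CG17}. Logarithmic sensitivity is studied by
Tao and Zhang \cite{TZ}, and a one-dimensional boundary control problem by Bapu
\cite{Ba}. All these results are local. The controllability results of Okposo and
Willie \cite{OW} concern a linearized model.

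The closest global result is due to Tao and Yang \cite{TY}. They prove small-time
global controllability to positive trajectories, with nonnegative densities, for a
chemotaxis-consumption model coupled to the Navier-Stokes equations in dimensions
two and three. They use boundary controls on the cells, on the chemical and on the
velocity, and the transport is carried out by the controlled fluid. A strong
prescribed flow is also the mechanism which suppresses blow-up in \cite{KX,HT}.
System \eqref{e} contains no fluid and has only one control, and we know of no
earlier global controllability result for it. For other parabolic equations with
superlinear terms the global property is known to fail: a localized control cannot
always prevent blow-up in semilinear heat equations \cite{FZ}, and the Burgers
equation is not globally null controllable in small time \cite{GI}.

Our approach is to let the chemical play the part of the fluid. By the fictitious
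control method (see \cite{GP}) we may add a second control, acting on $v$ in
$\omega$. We use it to create a large field $v$ which is subharmonic outside
$\omega$. This makes $u$ exponentially small, and the field can then be removed at
a polynomial cost because the $L^1$ norm of $u$ does not increase. This step is an
instance of Coron's return method \cite{Co}; $L^1$ estimates were used for the
global control of semilinear heat equations in \cite{LB}.

The main difficulty is to fill the domain again. The drift $\nabla v$ is governed
by a heat equation, so it cannot be switched on and off at will. We store in $v$,
in advance, a large oscillation of frequency $k$. It confines the cells to its
ridges, moves them over a distance independent of $k$, and dies out by itself. For
$N\geq2$ the cells slide along the ridges. For $N=1$ the ridges travel and take the
cells with them, as in the travelling potentials of \cite{Re}. The scheme of
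composing short, large impulses is borrowed from small-time bilinear control
\cite{BP,DPU}; here the impulses are part of the state and not of the control.

This leads to our first result.

\begin{theorem}\label{th-app}
Let $T>0$, $1\leq q<\infty$ and $\eps>0$. For all $(u_0,v_0),(u_1,v_1)\in X$ there
is $f\in L^\infty(Q)$ such that \eqref{e} has a solution on $[0,T]$ with
\[
|u(\cdot,T)-u_1|_q+\|v(\cdot,T)-v_1\|_{W^{1,q}(\Omega)}<\eps .
\]
\end{theorem}

Our main theorem removes the smallness condition from the theorem of Guo and Zhang.

\begin{theorem}\label{th-ex}
Let $N\geq1$ and $T>0$, and let $\omega\subset\Omega$ be any nonempty open set. For
every $(u_0,v_0)\in X$ and every trajectory $(\bar u,\bar v)$ on $[0,T]$ there is
$f\in L^\infty(Q)$ such that \eqref{e} has a solution on $[0,T]$ satisfying
\eqref{goal}. In particular, every initial value in $X$ can be steered to $(0,0)$
in arbitrarily small time.
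\end{theorem}

In spite of Remark \ref{rem-sign}, blow-up can be prevented without leaving the
nonnegative states.

\begin{theorem}\label{th-pos}
Let $T>0$ and let $(u_0,v_0)\in X$ be nonnegative. There is a bounded control $f$,
vanishing for $t>T$, such that the solution of \eqref{e} exists for all $t\geq0$
and is nonnegative and bounded in $\Omega\times(0,\infty)$.
\end{theorem}

The proofs are qualitative, and we claim no estimate for the size of $f$.
Section~2 contains the linear estimates and a stability lemma. Theorems
\ref{th-app}, \ref{th-ex} and \ref{th-pos} are proved in Sections 3, 4 and 5,
respectively. The letters $C$ and $c$ stand for positive constants which may change
from line to line. They never depend on the large parameters $A$ and $k$ of
Section~3.

\section{Preliminaries}

Replacing $(u,v,f)$ by $(\chi\delta u,\chi v,\chi\delta f)$, we assume from now on
that $\chi=\delta=1$. We write $u(t)$ for $u(\cdot,t)$. The following facts will be
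used.

\begin{itemize}
\item[(i)] Let $S(t)$ be the Neumann heat semigroup on $\Omega$. Its kernel
$K(t,x,\tilde x)$ is positive and symmetric, has integral one, and satisfies
(see \cite{EI} and \cite[Ch.~IV]{LSU})
\begin{equation}\label{gauss}
K+t^{1/2}|\nabla_xK|\leq Ct^{-N/2}e^{-c|x-\tilde x|^2/t},\qquad 0<t\leq1 .
\end{equation}
Put $S(t)\nabla\cdot F=-\int_\Omega\nabla_{\tilde x}K\cdot F\,d\tilde x$. From
\eqref{gauss} and $\int_\Omega\nabla_xK\,d\tilde x=0$ we get, for $0<t\leq1$ and
$1\leq p\leq\infty$,
\begin{gather}
|S(t)u|_\infty+t^{1/2}|\nabla S(t)u|_\infty\leq Ct^{-\frac N{2p}}|u|_p,\qquad
|S(t)\nabla\cdot F|_\infty\leq Ct^{-1/2}|F|_\infty,\label{sg1}\\
|S(t)v|_{1,\infty}\leq C\min\big\{|v|_{1,\infty},\,t^{-1/4}\|v\|_{C^{1/2}}\big\},
\label{sg2}
\end{gather}
where $C^{1/2}=C^{1/2}(\overline\Omega)$. For $t>1$ these bounds hold with $t=1$ on
the right. If $v\in W^{1,\infty}(\Omega)$, then $S(t)v\to v$ in $H^1(\Omega)$ as
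$t\to0$. By \eqref{sg2} the convergence also holds in every $W^{1,q}(\Omega)$ with
$q<\infty$, and hence in $C^{1/2}$.

\item[(ii)] For $s>0$ define
\[
[u]_s=\sup_{0<t\leq1}t^s|S(t)u|_\infty,\qquad
\|(u,v)\|_*=[u]_{2/3}+\|v\|_{C^{1/2}} .
\]
By \eqref{sg1}, $[u]_s\leq C|u|_p$ if $s\geq N/(2p)$. By \eqref{sg1} and
interpolation,
\begin{equation}\label{sg3}
|S(t)u|_{1,\infty}\leq Ct^{-\frac12-s}[u]_s,\qquad
\|S(t)u\|_{C^{1/2}}\leq Ct^{-\frac14-s}[u]_s,\qquad0<t\leq1.
\end{equation}
We write $u_k\rightharpoonup u$ if $\int_\Omega(u_k-u)\phi\to0$ for all
$\phi\in C(\overline\Omega)$. For $u_k,u\in L^\infty(\Omega)$ and $s<2/3$,
\begin{equation}\label{compact}
u_k\rightharpoonup u\quad\text{and}\quad\sup_k[u_k]_s<\infty
\quad\Longrightarrow\quad[u_k-u]_{2/3}\to0 .
\end{equation}
Indeed, the times $t\leq t_0$ contribute at most $Ct_0^{2/3-s}$, while the functions
$K(t,x,\cdot)$ with $t_0\leq t\leq1$ and $x\in\overline\Omega$ form a compact subset
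of $C(\overline\Omega)$.

\item[(iii)] For a bounded vector field $b$ and $w_0\in L^\infty(\Omega)$, the problem
\begin{equation}\label{fp}
\partial_tw=\nabla\cdot(\nabla w-wb)\ \text{ in }Q,\qquad
(\nabla w-wb)\cdot\nu=0\ \text{ on }\Sigma,\qquad w(0)=w_0
\end{equation}
has a unique weak solution, and this solution is bounded. Positivity and the
integral are preserved, so $|w(t)|_1$ is nonincreasing. If a term $-hw$ with bounded
$h\geq0$ is added to the right side, positivity is still preserved, and the modulus
of the new solution is at most the solution of \eqref{fp} with datum $|w_0|$.

\item[(iv)] We shall use the system with two controls
\begin{equation}\label{two}
\partial_tu=\nabla\cdot(\nabla u-u\nabla v)+f,\qquad
\partial_tv=\Delta v-\gamma v+u+g,\qquad \partial_\nu u=\partial_\nu v=0,
\end{equation}
where $f$ and $g$ are bounded and vanish outside $\omega$. By \eqref{sg1},
\eqref{sg2} and the contraction principle, it has a unique local solution for every
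initial value in $X$. The solution is continuous in $X$ for $t>0$, and in
$L^q(\Omega)\times W^{1,q}(\Omega)$, $q<\infty$, up to $t=0$. It can be continued as
long as $|\nabla v|_\infty$ stays bounded. The same is true for a feedback $f=-hu$
with $h$ bounded.

Suppose that $g$ is smooth. Since $u$ is locally H\"older continuous in
$\Omega\times(0,T]$, the interior Schauder estimates \cite{LSU} show that $\Delta v$
is locally bounded there. So for any $h\in C_c^\infty(\omega\times(0,T])$, the pair
$(u+h,v)$ solves \eqref{two} with the bounded controls
\begin{equation}\label{gauge}
f+\partial_th-\Delta h+\nabla\cdot(h\nabla v)\qquad\text{and}\qquad g-h .
\end{equation}
If $g\in C_c^\infty(\omega\times(0,T))$, the choice $h=g$ gives a solution of
\eqref{e} with the same initial and final states.

\item[(v)] (\textit{Local controllability}, \cite[Theorem 1.2]{GZ}) Let $p>N+2$ and
let $(\bar u,\bar v)$ be a trajectory on $[0,T]$. There is $c_1>0$ with the following
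property. If
\[
|u_0-\bar u(0)|_\infty+\|v_0-\bar v(0)\|_{W^{2-2/p,p}(\Omega)}\leq e^{-c_1(1+T+1/T)}
\]
and $\partial_\nu(v_0-\bar v(0))=0$, then for some $f\in L^\infty(Q)$ the system
\eqref{e} has a solution satisfying \eqref{goal}. This is needed only in Section~4.
\end{itemize}

The first lemma says that a large drift can concentrate mass only polynomially.

\begin{lemma}\label{poly}
Let $B\geq1$ be a continuous function of time such that $B(s)\leq eB(t)$ whenever
$0\leq t-s\leq B(t)^{-2}$. If $|b(x,t)|\leq B(t)$, the solution of \eqref{fp} satisfies
\[
|w(t)|_\infty\leq C(\Omega)B(t)^N|w_0|_\infty .
\]
\end{lemma}

\noindent\textit{Proof.}\quad Let $M$ be the supremum of $|w(t)|_\infty/B(t)^N$ over
a bounded time interval $[0,T]$. Let $\eta\in(0,1)$ and $r=\min\{t,\eta^2B(t)^{-2}\}$.
We have
\[
w(t)=S(r)w(t-r)-\int_{t-r}^tS(t-s)\nabla\cdot(wb)(s)\,ds .
\]
The first term is bounded by $|w_0|_\infty$ if $r=t$, and by
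$C\eta^{-N}B(t)^N|w_0|_1$ otherwise. The second is bounded by
$Cr^{1/2}B(t)^{N+1}M\leq C\eta B(t)^NM$. Thus
$M\leq C\eta^{-N}|w_0|_\infty+C\eta M$, and we take $\eta$ small.\hfill$\Box$

\medskip

Next, solutions depend continuously on the initial value in the weak norm
$\|\cdot\|_*$.

\begin{lemma}\label{stab}
Let $(u,v)$ solve \eqref{two} on $[0,T]$ with controls $(f,g)$. There are
$\eta_0,C>0$ with the following property. Suppose that
$(\tilde u_0,\tilde v_0)\in X$ and the control $\tilde g$ satisfy
\[
\eta:=\|(\tilde u_0-u(0),\tilde v_0-v(0))\|_*
+\|\tilde g-g\|_{L^3(0,T;L^\infty(\Omega))}\leq\eta_0 .
\]
Then the solution $(\tilde u,\tilde v)$ with initial value $(\tilde u_0,\tilde v_0)$
and controls $(f,\tilde g)$ exists on $[0,T]$, and
\[
t^{2/3}|\tilde u(t)-u(t)|_\infty+t^{1/4}|\tilde v(t)-v(t)|_{1,\infty}\leq C\eta,
\qquad0<t\leq T.
\]
\end{lemma}

\noindent\textit{Proof.}\quad As long as $(\tilde u,\tilde v)$ exists, the differences
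$y=\tilde u-u$ and $z=\tilde v-v$ satisfy
\begin{align*}
y(t)&=S(t)y(0)-\int_0^tS(t-s)\nabla\cdot(y\nabla v+u\nabla z+y\nabla z)\,ds,\\
z(t)&=e^{-\gamma t}S(t)z(0)+\int_0^te^{-\gamma(t-s)}S(t-s)(y+\tilde g-g)\,ds .
\end{align*}
For $\lambda>0$ let
$n(t)=\sup_{0<s\leq t}e^{-\lambda s}\big(s^{2/3}|y(s)|_\infty+s^{1/4}|z(s)|_{1,\infty}\big)$.
This function is continuous, and $n(0+)=0$. The quantities
\[
t^{2/3}\int_0^t(t-s)^{-\frac7{12}}s^{-\frac14}ds,\qquad
t^{1/4}\int_0^t(t-s)^{-\frac7{12}}s^{-\frac23}ds,\qquad
t^{2/3}\int_0^t(t-s)^{-\frac12}s^{-\frac{11}{12}}ds
\]
are bounded on $(0,T]$, and $e^{-\lambda r}\leq(\lambda r)^{-1/12}$. Therefore
\eqref{sg1} and \eqref{sg2} give
\[
n\leq C\eta+C\lambda^{-1/12}n+Ce^{\lambda T}n^2 .
\]
Fix $\lambda$ with $C\lambda^{-1/12}\leq1/2$. For small $\eta$, continuity yields
$n\leq4C\eta$. This bound also shows that the solution extends to $[0,T]$.\hfill$\Box$

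\medskip

Finally, we recall how to obtain smooth null controls for the heat equation.

\begin{lemma}\label{heat}
For $v_0\in W^{1,\infty}(\Omega)$ and $\tau>0$ there is
$g\in C_c^\infty(\omega\times(0,\tau))$ such that the solution of
$\partial_tv-\Delta v+\gamma v=g$, $\partial_\nu v=0$, $v(0)=v_0$ vanishes at time $\tau$.
\end{lemma}

\noindent\textit{Proof.}\quad Take a ball $\omega_0\Subset\omega$. The Neumann heat
equation is null controllable in any time by $L^2$ controls supported in $\omega_0$
\cite{FI}. So there is a solution $\hat v$ starting from $v_0$, with control supported
in $\overline{\omega_0}\times[\tau/3,2\tau/3]$, which vanishes for $t\geq2\tau/3$. Let
$v^0$ be the uncontrolled solution. Let $\zeta\in C_c^\infty(\omega)$ equal $1$ near
$\overline{\omega_0}$, and let the smooth function $\theta(t)$ equal $1$ for
$t\leq\tau/3$ and $0$ for $t\geq2\tau/3$. Then $v=(1-\zeta)\hat v+\zeta\theta v^0$
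solves the equation with
\[
g=2\nabla\zeta\cdot\nabla(\hat v-\theta v^0)+(\hat v-\theta v^0)\Delta\zeta
+\zeta\theta'v^0 .
\]
This function is supported in $\operatorname{supp}\zeta\times[\tau/3,2\tau/3]$, and it
is smooth by interior regularity.\hfill$\Box$

\section{Proof of Theorem \ref{th-app}}

For $Y,Z\in X$ we write $Y\reach Z$ if for every $\eps>0$ there are $\tau\in(0,\eps)$
and controls $f$ and $g\in C_c^\infty(\omega\times(0,\tau))$ such that the solution of
\eqref{two} starting from $Y$ exists on $[0,\tau]$ and satisfies
$\|(u(\tau),v(\tau))-Z\|_*<\eps$. Lemma \ref{stab} has two consequences. First, we may
equally allow $g\in C_c^\infty(\omega\times[0,\tau])$, since $g$ can be cut off near
$t=0$ and $t=\tau$. Secondly, controls can be concatenated:
\begin{equation}\label{chain}
\begin{gathered}
\text{if $Y\reach Y_k$ for each $k$, if such controls steer $Y_k$ to $Z_k$ in a time $t_k\to0$,}\\
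\text{and if $\|Z_k-Z\|_*\to0$, then $Y\reach Z$.}
\end{gathered}
\end{equation}
In particular, the relation is transitive. Our aim is to show that it holds for all
$Y$ and $Z$. We begin by emptying the domain.

\begin{lemma}\label{flush}
Let $(u_0,v_0)\in X$ and $p=2N$. There is $\tau_0>0$ such that the following holds for
$0<\tau\leq\tau_0$. Let $G\in C_c^\infty(\omega\times(0,2\tau))$ satisfy
$\partial_tG\geq0$ for $t\leq\tau$ and $G(\tau/4)\not\equiv0$. For all large $A$, the
solution of \eqref{two} with initial value $(u_0,v_0)$ and controls
\[
f=-A\mathbf 1_{\{t<\tau\}}Gu,\qquad g=AG
\]
exists for all $t\geq0$. It satisfies $|u(t)|_p\leq|u_0|_p+1$ and
$|u(t)|_\infty\leq CA^N$, and $|u(\tau')|_p\to0$ as $A\to\infty$ for each
$\tau'\geq\tau$.
\end{lemma}

\noindent\textit{Proof.}\quad Let $V$ solve
\begin{equation}\label{V}
\partial_tV-\Delta V+\gamma V=G,\qquad\partial_\nu V=0,\qquad V(0)=0 .
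\end{equation}
Then $\nabla V$ is bounded in $\Omega\times(0,\infty)$. For $t\leq\tau$ we have
$G\geq0$, and the maximum principle gives $V\geq0$ and $\partial_tV\geq0$. Since the
heat kernel is positive, $V\geq c$ on $\overline\Omega\times[\tau/2,\tau]$. Hence
\begin{equation}\label{subh}
\Delta V+G=\partial_tV+\gamma V\geq c\,\mathbf 1_{\{t\geq\tau/2\}}
\qquad\text{in }\Omega\times[0,\tau].
\end{equation}

Put $r=|u_0|_p+1$. Let $[0,t^*)$ be the maximal interval on which the solution exists
and $|u(t)|_p<r$. The function $z=v-AV$ solves $\partial_tz-\Delta z+\gamma z=u$ with
$z(0)=v_0$. So on this interval
\[
|\nabla z(t)|_\infty\leq C|v_0|_{1,\infty}
+Cr\int_0^\infty e^{-\gamma s}(1+s^{-3/4})\,ds=:M,
\]
and $M$ is independent of $\tau$, $G$ and $A$. For $t<\min\{\tau,t^*\}$, testing the
first equation with $u^{p-1}$ gives
\begin{align*}
\frac d{dt}|u|_p^p&=-p(p-1)\int_\Omega u^{p-2}\nabla u\cdot(\nabla u-u\nabla z)
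-A\int_\Omega\big((p-1)\Delta V+pG\big)u^p\\
&\leq\frac{p^2M^2}4|u|_p^p-(p-1)A\int_\Omega(\Delta V+G)u^p .
\end{align*}
Choose $\tau_0$ with $e^{pM^2\tau_0/4}|u_0|_p<r$. By \eqref{subh} and the continuation
criterion in (iv), we obtain $t^*>\tau$ and $|u(\tau)|_p\leq re^{-cA}$.

On $[0,t^*)$ we have $|\nabla v|\leq CA$ for $A\geq1$. By (iii) and Lemma \ref{poly},
$|u(t)|_\infty\leq CA^N$. For $\tau\leq t<t^*$ we also have
$|u(t)|_1\leq|u(\tau)|_1\leq Ce^{-cA}$, and therefore $|u(t)|_p\leq CA^Ne^{-cA/p}$.
For large $A$ this is less than $r/2$, so $t^*=\infty$.\hfill$\Box$

\begin{proposition}\label{empty}
For all $(u_0,v_0)\in X$ and $v_1\in W^{1,\infty}(\Omega)$ we have
$(u_0,v_0)\reach(0,v_1)$.
\end{proposition}

\noindent\textit{Proof.}\quad Take $G$ as in Lemma \ref{flush}, supported in
$\{t<3\tau/2\}$. Add to it a control on $(3\tau/2,2\tau)$, given by Lemma \ref{heat},
so that the solution of \eqref{V} vanishes at time $2\tau$. Then $v(2\tau)=z(2\tau)$.
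Since $[u(t)]_{1/4}\leq Cr$, \eqref{sg3} gives
\[
\|v(2\tau)-e^{-2\gamma\tau}S(2\tau)v_0\|_{C^{1/2}}\leq C(\Omega)r\tau^{1/2}.
\]
Choosing first $\tau$ small and then $A$ large, we find $(u_0,v_0)\reach(0,v_0)$.

If the solution starts from $(0,v_0)$ and $f=0$, then $u$ remains zero. By Lemma
\ref{heat} applied to $v_0-v_1$, we can reach $(0,e^{-\gamma\tau}S(\tau)v_1)$ in any
time $\tau$. Thus $(0,v_0)\reach(0,v_1)$.\hfill$\Box$

\medskip

We now consider the densities which can be reached together with an arbitrary chemical
field:
\[
\U=\{u\in L^\infty(\Omega):\ (0,0)\reach(u,v)\text{ for all }v\in W^{1,\infty}(\Omega)\}.
\]
Proposition \ref{empty} shows that $0\in\U$. By (ii), $\U$ is closed in
$L^\infty(\Omega)$ for the norm $|\cdot|_N$. Moreover,
\begin{equation}\label{load}
\U+C_c^\infty(\omega)\subset\U .
\end{equation}
To see this, let $w\in C_c^\infty(\omega)$ and let $(u,v)$ be the uncontrolled solution
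starting from $(u_0,v_0)$. Apply \eqref{gauge} on $[0,\tau]$ with $h=\theta(t)w$, where
$\theta=0$ near $0$ and $\theta(\tau)=1$. The final state is $(u(\tau)+w,v(\tau))$.
Letting $\tau\to0$ gives $(u_0,v_0)\reach(u_0+w,v_0)$.

It remains to move mass out of $\omega$. In what follows $k$ is a large integer. Given
numbers $\tau_k\geq0$ with $\tau_k\to0$, put
\[
t_k=\tau_k+k^{-3/2},\qquad E_k(t)=e^{k^2(\tau_k-t)},\qquad\sigma=\frac12+\frac1{48N}.
\]
We call $W_k\in C^\infty(\overline\Omega\times[0,t_k])$ a \textit{transport sequence}
if $\partial_\nu W_k=0$ and, for all large $k$,
\begin{gather}
\partial_tW_k-\Delta W_k+\gamma W_k=g_k+r_k,\qquad
g_k\in C_c^\infty(\omega\times[0,t_k]),\quad|r_k|\leq1,\label{W1}\\
|W_k|+|\nabla W_k|\leq k^6E_k(t).\label{W2}
\end{gather}
Vector fields $b_k$ on $\Omega\times(0,t_k)$ are called \textit{admissible} for $W_k$ if
\begin{equation}\label{adm}
|b_k-\nabla W_k|\leq k^{1/2}(1+E_k(t)).
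\end{equation}
Lemma \ref{poly} applies to such fields with $B(t)=2k^6(1+E_k(t))$. The next lemma
reduces our task to a linear problem.

\begin{lemma}\label{crit}
Let $u_0\in\U$ and $u_1\in L^\infty(\Omega)$, and let $W_k$ be a transport sequence.
Suppose that for every admissible sequence $b_k$, the solutions $w_k$ of \eqref{fp} with
$b=b_k$ and $w_k(0)=u_0$ satisfy
\begin{equation}\label{hyp}
\limsup_{k\to\infty}\sup_{0\leq t\leq t_k}[w_k(t)]_\sigma<\infty,\qquad
w_k(t_k)\rightharpoonup u_1 .
\end{equation}
Then $u_1\in\U$.
\end{lemma}

\noindent\textit{Proof.}\quad Fix $v_1\in W^{1,\infty}(\Omega)$ and put
$Y_k=(u_0,v_1+W_k(0))$. Since $u_0\in\U$, we have $(0,0)\reach Y_k$. Let $(u_k,v_k)$
solve \eqref{two} with initial value $Y_k$ and controls $(0,g_k)$. Then $z_k=v_k-W_k$
is given by
\begin{equation}\label{zk}
z_k(t)=e^{-\gamma t}S(t)v_1+\int_0^te^{-\gamma(t-s)}S(t-s)(u_k-r_k)(s)\,ds .
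\end{equation}
Let $[0,t_k^*)\subset[0,t_k)$ be the maximal interval on which the solution exists and
$|\nabla z_k(t)|_\infty\leq k^{1/2}(1+E_k(t))$. It is nonempty for large $k$. Put
$b_k=\nabla v_k$ for $t<t_k^*$ and $b_k=\nabla W_k$ for $t\geq t_k^*$. These fields are
admissible, and $u_k=w_k$ for $t<t_k^*$. By \eqref{hyp} and Lemma \ref{poly},
$[u_k(t)]_\sigma\leq C$ and $|u_k(t)|_\infty\leq CB(t)^N$ on this interval. Inserting
these bounds in \eqref{zk}, we get
\[
|\nabla z_k(t)|_\infty\leq C+C\int_0^t(t-s)^{-1/2}\min\{B(s)^N,(t-s)^{-\sigma}\}\,ds .
\]
Split the integral at $t-s=B(t)^{-2N}$. Using $B(s)\leq eB(t)$ on the part near $s=t$,
we obtain
\[
|\nabla z_k(t)|_\infty\leq CB(t)^{N(2\sigma-1)}=CB(t)^{1/24}\leq Ck^{1/4}(1+E_k(t)).
\]
Consequently, for large $k$, $t_k^*=t_k$ and the solution exists on $[0,t_k]$.

By \eqref{hyp} and \eqref{compact}, $[u_k(t_k)-u_1]_{2/3}\to0$. By \eqref{sg3}, the
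integral in \eqref{zk} is $O(t_k^{3/4-\sigma})$ in $C^{1/2}$, so $z_k(t_k)\to v_1$ in
$C^{1/2}$. Finally, $|W_k(t_k)|_{1,\infty}\leq Ck^6e^{-\sqrt k}$ by \eqref{W2}. Now
\eqref{chain} gives $(0,0)\reach(u_1,v_1)$.\hfill$\Box$

\medskip

To verify \eqref{hyp} we use test functions. We often omit the index $k$, and write
\[
x=(x',y)\in\R^{N-1}\times\R,\qquad b=(b',b_y),\qquad
L=\partial_t+\Delta+b\cdot\nabla,\qquad\lambda=k^{1/2}.
\]
A \textit{box} is a product of bounded intervals, and $P^\eps$ is the box $P$ enlarged
by $\eps$ on each side.

\begin{lemma}\label{conf}
Let $R\Subset\Omega$ be an open box. Let $\Phi>0$ be smooth on
$\overline R\times[0,t_k]$, with $\Phi>2$ on $\partial R\times[0,t_k]$ and
$L\Phi\leq\kappa(t)\Phi$ for some $\kappa\geq0$. Let $w$ solve \eqref{fp}, where
$w_0\geq0$ vanishes outside $R$. Then the integral of $w(t)$ over
$\Omega\setminus\{x\in R:\Phi(x,t)<2\}$ is at most
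\[
\exp\Big(\int_0^{t_k}\kappa\,dt\Big)\int_Rw_0\,\Phi(\cdot,0)\,dx .
\]
\end{lemma}

\noindent\textit{Proof.}\quad Take a smooth, concave, nondecreasing function $F$ on
$[0,\infty)$ with $F(0)=0$, $F(s)\leq s$, and $F=1$ on $[2,\infty)$. Put $\phi=F(\Phi)$
in $R$ and $\phi=1$ outside $R$. Then $\phi$ is smooth, and
$L\phi\leq\kappa\Phi F'(\Phi)\leq\kappa\phi$ in $R$. Hence
$\frac d{dt}\int_\Omega w\phi=\int_\Omega wL\phi\leq\kappa\int_\Omega w\phi$, and the
claim follows.\hfill$\Box$

\medskip

The following test functions show that mass does not pass from one ridge to the next.
Fix a smooth $2\pi$-periodic function $\varrho$ with mean one, which is the square of a
smooth function and is supported in $\{\sin\theta\geq1/2\}$. Then
$|\varrho'|\leq C\sqrt\varrho$. The staircase $H(y)=\int_0^y\varrho(ks)\,ds$ satisfies
$|H(y)-y|\leq C/k$.

\begin{lemma}\label{gate}
Let $0\leq\alpha\leq k^{1/2}$ and $\theta=k(y-\alpha t)$. Suppose that in
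$R\times[0,t_k]$, for both choices of sign,
\begin{equation}\label{trap}
\pm\partial_yW_k\leq-\tfrac k4E_k(t)\qquad\text{wherever }\pm\sin\theta\geq\tfrac12 .
\end{equation}
If $b$ is admissible and $k$ is large, the functions
$\Psi_\pm=\exp\big(\lambda H(\pm(y-\alpha t))\big)$ satisfy
$L\Psi_\pm\leq\kappa(t)\Psi_\pm$ in $R$, where $\kappa\geq0$ and
$\int_0^{t_k}\kappa\,dt\leq C$.
\end{lemma}

\noindent\textit{Proof.}\quad With $\varrho$ and $\varrho'$ evaluated at $\pm\theta$,
\[
L\Psi_\pm=\lambda\big(\pm(b_y-\alpha)\varrho+k\varrho'+\lambda\varrho^2\big)\Psi_\pm .
\]
By \eqref{adm} and \eqref{trap}, the bracket is at most
$-\frac k8E_k\varrho+Ck\sqrt\varrho\leq Ck\min\{1,1/E_k\}$. So we can take
$\kappa=Ck^{3/2}\min\{1,1/E_k\}$, because
$\int_0^{t_k}\min\{1,1/E_k\}\,dt\leq k^{-2}+k^{-3/2}$.\hfill$\Box$

\medskip

We can now translate pieces of the density.

\begin{proposition}\label{slide}
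Let $N\geq2$. Let $R_1,\dots,R_n\Subset\Omega$ be open boxes with disjoint closures, and
let $\xi^1,\dots,\xi^n\in\R^N$ be orthogonal to one and the same coordinate axis.
Suppose that $w^j\in L^\infty(\Omega)$ is supported in a closed box $P_j$ with
$P_j\cup(P_j+\xi^j)\subset R_j$. Then
\[
\sum_jw^j\in\U\quad\Longrightarrow\quad\sum_jw^j(\cdot-\xi^j)\in\U .
\]
\end{proposition}

\noindent\textit{Proof.}\quad We may assume that the axis is the $y$-axis. Take
$\tau_k=0$, so that $t_k=k^{-3/2}$ and $E_k\leq1$.

\textit{Step 1: the transport sequence.} For $a\in C_c^\infty(\Omega)$ and
$l\in\{k,2k\}$ put
\[
U_l[a]=e^{-(l^2+\gamma)t}\,\mathrm{Re}\Big(e^{ily}\sum_{j=0}^6\frac{t^j}{j!}D_l^ja\Big),
\qquad D_l=2il\partial_y+\Delta .
\]
The sum telescopes under $\partial_t-D_l$, so that
\[
(\partial_t-\Delta+\gamma)U_l[a]
=-e^{-(l^2+\gamma)t}\,\frac{t^6}{6!}\,\mathrm{Re}\big(e^{ily}D_l^7a\big)=O(k^{-5}).
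\]
Since $kt\leq1$, we also have $|U_l[a]|+|\nabla U_l[a]|\leq Cke^{-k^2t}$. Choose
$a_0,a_1\in C_c^\infty(\Omega)$ with $a_0=1$ and $a_1=\xi^j\cdot x$ on $R_j$, and set
\[
W_k=k^4U_k[a_0]+\mu U_{2k}[a_1],\qquad\mu=4k^2+\gamma .
\]
This is a transport sequence with $g_k=0$.

Fix $j$ and write $R=R_j$ and $\xi=\xi^j$. In $R$ we have $D_la_0=D_la_1=0$, and so
\[
W_k=k^4e^{-(k^2+\gamma)t}\cos ky+\mu e^{-\mu t}(\xi\cdot x)\cos2ky .
\]
The first term traps the mass near the hyperplanes $\sin ky=0$. On all these
hyperplanes the second term produces the same velocity. More precisely, with
$\xi(t)=(1-e^{-\mu t})\xi$ and for large $k$,
\begin{equation}\label{ridge}
\begin{gathered}
\nabla_{x'}W_k=(1-2\sin^2ky)\,\partial_t\xi'(t),\\
\partial_yW_k=-d(x,t)\sin ky,\qquad d(x,t)\geq\tfrac12k^5e^{-(k^2+\gamma)t}.
\end{gathered}
\end{equation}
In particular, \eqref{trap} holds with $\alpha=0$.

Let $b$ be admissible. Put $\tilde b=b'-\partial_t\xi'(t)$ and
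$\psi(y)=1-k^{-1}\cos ky$. By \eqref{adm} and \eqref{ridge}, in $R$,
\[
|\tilde b|^2\leq Ck^4e^{-\mu t}\sin^2ky+Ck,\qquad
\partial_y^2\psi+b_y\partial_y\psi\leq Ck-\tfrac12k^5e^{-\mu t}\sin^2ky .
\]
Hence, for every fixed $M>0$ and all large $k$,
\begin{equation}\label{key}
\partial_y^2\psi+b_y\partial_y\psi+M|\tilde b|^2\psi\leq C_Mk\psi
\qquad\text{in }R\times(0,t_k).
\end{equation}

\textit{Step 2: location of the mass.} Let $w$ solve \eqref{fp}, where $w_0\geq0$ is
bounded and supported in a box $P=\prod_i[-c_i^-,c_i^+]\subset P_j$. Let $\eps>0$ be so
small that $P^{3\eps}+s\xi\subset R$ for $0\leq s\leq1$. Define
\begin{equation}\label{Phi}
\Phi=\sum_\pm\Big(e^{-\lambda(c_N^\pm+\eps)}\Psi_\pm
+\psi(y)\sum_{i<N}e^{\lambda(\pm(x_i-\xi_i(t))-c_i^\pm-\eps)}\Big).
\end{equation}
Since $\lambda|\tilde b_i|\leq k+|\tilde b|^2$, \eqref{key} gives
\begin{align*}
L\big(\psi e^{\pm\lambda(x_i-\xi_i(t))}\big)
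&=\big(\partial_y^2\psi+b_y\partial_y\psi+(\lambda^2\pm\lambda\tilde b_i)\psi\big)
e^{\pm\lambda(x_i-\xi_i(t))}\\
&\leq Ck\psi e^{\pm\lambda(x_i-\xi_i(t))}.
\end{align*}
Together with Lemma \ref{gate}, this shows that $L\Phi\leq\kappa\Phi$ with
$\int_0^{t_k}\kappa\,dt\leq C$. Moreover, $\Phi(\cdot,0)\leq Ce^{-\eps\lambda}$ on $P$,
and $\Phi>2$ outside $P^{2\eps}+\xi(t)$ for large $k$. By Lemma \ref{conf},
\begin{equation}\label{tail}
\int_{\Omega\setminus(P^{2\eps}+\xi(t))}w(t)\,dx\leq Ce^{-\eps\sqrt k},
\qquad0\leq t\leq t_k .
\end{equation}

Split each $w^j$ into finitely many pieces of constant sign, supported in boxes of
diameter at most $\eps$. Under the linear equation \eqref{fp} each piece keeps its mass.
By \eqref{tail}, all but $o(1)$ of this mass lies at time $t_k$ within distance $C\eps$
of the initial box translated by $\xi^j$. As $\eps$ is arbitrary, the second condition
in \eqref{hyp} holds with $u_1=\sum_jw^j(\cdot-\xi^j)$.

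\textit{Step 3: the mass concentrates in one direction only.} By linearity, it remains
to bound $[w(t)]_\sigma$ for $w$ as in Step 2 with $P=P_j$. Let $p=24N^2$. Choose
$\zeta\in C_c^\infty(R)$ with $0\leq\zeta\leq1$ and $\zeta=1$ near all the boxes
$P^{2\eps}+s\xi$, $0\leq s\leq1$. Lemma \ref{poly} gives $|w(t)|_\infty\leq Ck^{6N}$. By
\eqref{tail}, the $L^p$ norm of $w(t)$ outside these boxes decays faster than any power
of $k$, uniformly in $t$. In particular,
$[(1-\zeta)w]_\sigma\leq C|(1-\zeta)w|_p\leq C$.

The function $\tilde w=\zeta w$, extended by zero, satisfies in $\R^N$
\[
\partial_t\tilde w=\Delta\tilde w-\nabla\cdot(\tilde wb)
+w(\Delta\zeta+b\cdot\nabla\zeta)-2\nabla\cdot(w\nabla\zeta).
\]
Multiply by $\psi$ and integrate in $y$. For $m(x',t)=\int\tilde w\psi\,dy$ we obtain
\[
\partial_tm+\partial_t\xi'(t)\cdot\nabla m-\Delta m
=-\nabla\cdot(J+F_1)+\int\tilde w\,(\partial_y^2\psi+b_y\partial_y\psi)\,dy+F_0
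\quad\text{in }\R^{N-1}.
\]
Here $J=\int\tilde w\psi\tilde b\,dy$. The terms $F_0$ and $F_1$ come from the
derivatives of $\zeta$, and their norms in $L^p(\R^{N-1})$ are at most $1$ for large
$k$. By the Cauchy-Schwarz inequality, $|J|^2\leq m\int\tilde w\psi|\tilde b|^2dy$. We
test the equation with $m^{p-1}$ and use
$\nabla m\cdot(J+F_1)\leq|\nabla m|^2+\frac12|J|^2+\frac12|F_1|^2$. This gives
\begin{align*}
\frac1p\frac d{dt}\int m^pdx'
&\leq\iint m^{p-1}\tilde w\Big(\partial_y^2\psi+b_y\partial_y\psi
+\frac{p-1}2|\tilde b|^2\psi\Big)dy\,dx'+C\Big(1+\int m^pdx'\Big)\\
&\leq Ck\Big(1+\int m^pdx'\Big),
\end{align*}
where \eqref{key} was used in the last line. Since $kt_k\leq1$, Gronwall's inequality
yields $\|m(t)\|_{L^p(\R^{N-1})}\leq C$. Finally, \eqref{gauss} and H\"older's
inequality give, for $0<r\leq1$,
\[
(S(r)\tilde w(t))(x)\leq Cr^{-N/2}\int e^{-c|x'-\tilde x'|^2/r}m(\tilde x',t)\,d\tilde x'
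\leq Cr^{-\frac12-\frac{N-1}{2p}}\leq Cr^{-\sigma}.
\]
This proves the first condition in \eqref{hyp}, and Lemma \ref{crit} applies.\hfill$\Box$

\medskip

In one dimension the ridges are points, and we have to move the ridges themselves.

\begin{proposition}\label{belt}
Let $\Omega=(\ell_-,\ell_+)$, $h>0$ and $[-h,h]\subset\omega$. Let
$w^+,w^-\in L^\infty(\Omega)$ have compact supports in $(0,\ell_+-h)$ and
$(\ell_-+h,0)$, respectively. Then
\[
w^++w^-\in\U\quad\Longrightarrow\quad w^+(\cdot-h)+w^-(\cdot+h)\in\U .
\]
\end{proposition}

\noindent\textit{Proof.}\quad Choose $d\in(0,h)$ such that the supports of $w^+$ and
$w^-$ lie in $(d,\ell_+-h-d)$ and $(\ell_-+h+d,-d)$. Put
\[
\alpha=\sqrt{\log k},\qquad\tau_k=h/\alpha,\qquad\beta=\alpha/2+ik,
\]
and
\[
W^+=e^{k^2\tau_k-\gamma t+\alpha\ell_+/2}\,
\mathrm{Re}\Big(e^{\beta^2t}\big(e^{-\beta x}+e^{\beta(x-2\ell_+)}\big)\Big).
\]
Then $(\partial_t-\partial_x^2+\gamma)W^+=0$ and $\partial_xW^+(\ell_+,t)=0$. Define
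$W^-$ by the same formula with $-x$ and $-\ell_-$ in place of $x$ and $\ell_+$. Let
$\zeta$ be smooth, with $\zeta=0$ on $(-\infty,0]$ and $\zeta=1$ on $[d,\infty)$, and set
\[
W_k=\zeta(x)W^++\zeta(-x)W^- .
\]
Then \eqref{W1} holds with $r_k=0$ and with $g_k$ supported in $[-d,d]\times[0,t_k]$.

With $\theta=k(x-\alpha t)$ we can write
\[
W^+=a\,\mathrm{Re}\Big(e^{-i\theta}\big(1+e^{-2\beta(\ell_+-x)}\big)\Big),\qquad
a=E_k(t)\,e^{(\alpha^2/4-\gamma)t+\alpha(\ell_+-x)/2}.
\]
For large $k$ we have $E_k\leq a\leq kE_k$ on $[0,\ell_+]\times[0,t_k]$. The same is
true on the left of the origin, so \eqref{W2} holds. In $R=(d,\ell_+-d)$,
\[
\partial_xW_k=-ka\big(\sin\theta+O(\alpha/k+e^{-\alpha d})\big),
\]
which gives \eqref{trap} with $y=x$.

We now repeat Step 2 of the previous proof with $\xi(t)=\alpha t$. The sum over $i<N$ in
\eqref{Phi} is empty, so Lemmas \ref{conf} and \ref{gate} alone yield \eqref{tail}. Since
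$\alpha t_k\to h$, the solution of \eqref{fp} with datum $w^+$ converges weakly at time
$t_k$ to $w^+(\cdot-h)$. The datum $w^-$ is treated by symmetry. The first condition in
\eqref{hyp} is automatic, because $[w(t)]_\sigma\leq C|w(t)|_1\leq C|w_0|_1$ when $N=1$.
Lemma \ref{crit} completes the proof.\hfill$\Box$

\vspace{0.3cm}

\noindent\textbf{Proof of Theorem \ref{th-app}.} We first show that
$\U=L^\infty(\Omega)$. It is enough to find a subset of $\U$ which is dense for
$|\cdot|_N$.

Let $N\geq2$. Take a connected open set $\Omega'\Subset\Omega$ which meets $\omega$. Let
$\mathcal D$ be the family of open cubes of a grid which meet $\Omega'$. If the grid is
fine enough, their closures lie in $\Omega$ and one of them, $D_0$, lies in $\omega$.
Call two cubes adjacent if they share a face. The resulting graph is connected, since
removing the faces of codimension two does not disconnect $\Omega'$.

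Let $w_D\in C_c^\infty(D)$ be given for each $D\in\mathcal D$. We place these functions
one at a time, in order of nonincreasing graph distance from $D_0$. To place $w_D$, we
create its translate in $D_0$ by \eqref{load}, and move it along a shortest path from
$D_0$ to $D$. No cube of this path has been filled before. Each step of the path is an
application of Proposition \ref{slide}. For the moving piece, the box is the slightly
shrunk union of the two adjacent closed cubes. For each piece already placed, the box is
its own slightly shrunk cube and $\xi^j=0$. Thus $\sum_Dw_D\in\U$. As $\Omega'$ exhausts
$\Omega$, these sums are dense in $L^N(\Omega)$.

Let $N=1$. After a translation we may assume that $[-h,h]\subset\omega$ for some $h>0$.
The sums $\sum_{j=0}^nw_j$ with $w_j\in C_c^\infty(\Omega\cap\{jh<|x|<(j+1)h\})$ are
dense in $L^1(\Omega)$. For $0\leq m\leq n+1$, let $w^{(m)}$ be the function obtained by
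shifting both halves of $\sum_{j\geq m}w_j$ towards the origin by $mh$. Then
$w^{(n+1)}=0$. Also, $w^{(m)}$ is the outward shift of $w^{(m+1)}$ by $h$, plus an
element of $C_c^\infty(\omega)$. By Proposition \ref{belt}, \eqref{load} and downward
induction, $w^{(0)}=\sum_jw_j\in\U$.

In both cases, with Proposition \ref{empty}, we have shown that
\[
(u_0,v_0)\reach(0,0)\reach(u_1,v_1).
\]
It remains to adjust the norm and the time. Let $\mathcal O$ be the set of states in $X$
at distance less than $\eps$ from $(u_1,v_1)$ in $L^q(\Omega)\times W^{1,q}(\Omega)$.
Choose $s\in(0,T/4)$ such that the uncontrolled solution starting from $(u_1,v_1)$ lies
in $\mathcal O$ at time $s$. By Lemma \ref{stab}, the same holds for all initial values
close enough to $(u_1,v_1)$ in $\|\cdot\|_*$. So some controls steer $(0,0)$ into
$\mathcal O$ in a time $T_2<T/2$. By Lemma \ref{stab} again, these controls steer every
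$Y\in X$ with $\|Y\|_*<\eta$ into $\mathcal O$, for some $\eta>0$.

Apply Lemma \ref{stab} to the zero solution. It gives $\eta'>0$ such that uncontrolled
solutions starting in $\{\|Y\|_*<\eta'\}$ exist on $[0,T]$ and lie in
$\{\|Y\|_*<\eta\}$ at all times in $[T/4,T]$. Now steer $(u_0,v_0)$ into
$\{\|Y\|_*<\eta'\}$ in a time $T_1<T/4$, use no control during the time $T-T_1-T_2$, and
then use the controls above. This gives a solution of \eqref{two} on $[0,T]$, with
$g\in C_c^\infty(\omega\times(0,T))$, which ends in $\mathcal O$. Finally,
\eqref{gauge} with $h=g$ turns it into a solution of \eqref{e}.\hfill$\Box$

\section{Proof of Theorem \ref{th-ex}}

Fix $p>N+2$ and let $\eta>0$ be small. The norm of
$L^{2N}(\Omega)\times W^{1,2N}(\Omega)$ dominates $\|\cdot\|_*$. By Theorem
\ref{th-app}, there is a control on $(0,T/3)$ for which
\[
\|(u-\bar u,v-\bar v)(T/3)\|_*\leq\eta .
\]
Take $f=0$ on $(T/3,2T/3)$. By Lemma \ref{stab}, the solution exists up to time $2T/3$,
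and
\[
|u(t)-\bar u(t)|_\infty+|v(t)-\bar v(t)|_\infty\leq C\eta,\qquad T/2\leq t\leq2T/3,
\]
with $C$ independent of $\eta$. The function $z=(t-T/2)(v-\bar v)$ vanishes at $t=T/2$
and satisfies
\[
\partial_tz-\Delta z+\gamma z=(t-T/2)(u-\bar u)+v-\bar v,\qquad\partial_\nu z=0 .
\]
By $L^p$ regularity \cite[Ch.~IV]{LSU}, its norm in
$W^{2,1}_p(\Omega\times(T/2,2T/3))$ is at most $C\eta$. Taking the trace at $t=2T/3$, we
see that $(v-\bar v)(2T/3)$ has zero normal derivative, and that
\[
|(u-\bar u)(2T/3)|_\infty+\|(v-\bar v)(2T/3)\|_{W^{2-2/p,p}(\Omega)}\leq C\eta .
\]
For $\eta$ small enough, the local result (v) of Section 2 applies on the interval
$(2T/3,T)$. It provides a bounded control for which \eqref{goal} holds. On this interval
$u$ is bounded, and hence so is $\nabla v$, by \eqref{sg1} and \eqref{sg2}. Joining the
three controls proves the theorem.\hfill$\Box$

\section{Proof of Theorem \ref{th-pos}}

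Apply Lemma \ref{flush} with $2\tau<T$, with $G\geq0$, and with a fixed large $A$. We
obtain a global solution $(u,v)$ of \eqref{two} with $|u(t)|_\infty\leq CA^N$ for all
$t\geq0$. Since $u_0\geq0$ and $f=-A\mathbf 1_{\{t<\tau\}}Gu$, we have $u\geq0$ by (iii).
The source $u+AG$ in the second equation is then nonnegative and bounded. As $\gamma>0$,
the function $v$ is nonnegative and bounded too. By \eqref{gauge} with $h=AG$, the pair
$(u+AG,v)$ solves \eqref{e} with initial value $(u_0,v_0)$ and with a bounded control
which vanishes for $t>2\tau$.\hfill$\Box$

\begin{thebibliography}{99}

\bibitem{Ba} Bapu, M. M., \textit{Local null controllability of a parabolic-elliptic
chemotaxis system by a Neumann boundary control}, arXiv:2611.02621 (2026).

\bibitem{BP} Beauchard, K., Pozzoli, E., \textit{Small-time approximate controllability
of bilinear Schr\"odinger equations and diffeomorphisms}, arXiv:2410.02383 (2024).

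\bibitem{CG15} Chaves-Silva, F. W., Guerrero, S., \textit{A uniform controllability
result for the Keller-Segel system}, Asymptot. Anal., 92 (2015), 313-338.

\bibitem{CG17} Chaves-Silva, F. W., Guerrero, S., \textit{A controllability result for a
chemotaxis-fluid model}, J. Differential Equations, 262 (2017), 4863-4905.

\bibitem{Co} Coron, J.-M., \textit{Control and Nonlinearity}, AMS, Providence, RI, 2007.

\bibitem{DPU} Duca, A., Pozzoli, E., Urbani, C., \textit{On the small-time bilinear
control of a nonlinear heat equation: global approximate controllability and exact
controllability to trajectories}, arXiv:2407.10521 (2024).

\bibitem{EI} Eidel'man, S. D., Ivasishen, S. D., \textit{Investigation of the Green
matrix for a homogeneous parabolic boundary value problem}, Trans. Moscow Math. Soc.,
23 (1970), 179-242.

\bibitem{FZ} Fern\'andez-Cara, E., Zuazua, E., \textit{Null and approximate
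controllability for weakly blowing up semilinear heat equations}, Ann. Inst. H.
Poincar\'e Anal. Non Lin\'eaire, 17 (2000), 583-616.

\bibitem{FI} Fursikov, A. V., Imanuvilov, O. Yu., \textit{Controllability of Evolution
Equations}, Lecture Notes Series 34, Seoul National University, 1996.

\bibitem{GP} Gonz\'alez-Burgos, M., P\'erez-Garc\'{\i}a, R., \textit{Controllability
results for some nonlinear coupled parabolic systems by one control force}, Asymptot.
Anal., 46 (2006), 123-162.

\bibitem{GI} Guerrero, S., Imanuvilov, O. Yu., \textit{Remarks on global controllability
for the Burgers equation with two control forces}, Ann. Inst. H. Poincar\'e Anal. Non
Lin\'eaire, 24 (2007), 897-906.

\bibitem{GZ} Guo, B.-Z., Zhang, L., \textit{Local exact controllability of a parabolic
system of chemotaxis}, arXiv:1303.4581 (2013).

\bibitem{GZ14} Guo, B.-Z., Zhang, L., \textit{Local null controllability for a chemotaxis
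system of parabolic-elliptic type}, Systems Control Lett., 65 (2014), 106-111.

\bibitem{GZ16} Guo, B.-Z., Zhang, L., \textit{Local exact controllability to positive
trajectory for parabolic system of chemotaxis}, Math. Control Relat. Fields, 6 (2016),
143-165.

\bibitem{HT} He, S., Tadmor, E., \textit{Suppressing chemotactic blow-up through a fast
splitting scenario on the plane}, Arch. Ration. Mech. Anal., 232 (2019), 951-986.

\bibitem{HV} Herrero, M. A., Vel\'azquez, J. J. L., \textit{A blow-up mechanism for a
chemotaxis model}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4), 24 (1997), 633-683.

\bibitem{Ho} Horstmann, D., \textit{From 1970 until present: the Keller-Segel model in
chemotaxis and its consequences I}, Jahresber. Deutsch. Math.-Verein., 105 (2003),
103-165.

\bibitem{KS} Keller, E. F., Segel, L. A., \textit{Initiation of slime mold aggregation
viewed as an instability}, J. Theor. Biol., 26 (1970), 399-415.

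\bibitem{KX} Kiselev, A., Xu, X., \textit{Suppression of chemotactic explosion by
mixing}, Arch. Ration. Mech. Anal., 222 (2016), 1077-1112.

\bibitem{LSU} Ladyzhenskaya, O. A., Solonnikov, V. A., Ural'ceva, N. N., \textit{Linear
and Quasi-linear Equations of Parabolic Type}, AMS, Providence, RI, 1968.

\bibitem{LB} Le Balc'h, K., \textit{Global null-controllability and
nonnegative-controllability of slightly superlinear heat equations}, J. Math. Pures
Appl., 135 (2020), 103-139.

\bibitem{OW} Okposo, N., Willie, R., \textit{Well-posedness, blow-up dynamics and
controllability of the classical chemotaxis model}, Adv. Pure Appl. Math.,
doi:10.1515/apam-2017-0122.

\bibitem{Re} Reimann, P., \textit{Brownian motors: noisy transport far from
equilibrium}, Phys. Rep., 361 (2002), 57-265.

\bibitem{TY} Tao, Q., Yang, Y., \textit{Small-time global boundary controllability of
chemotaxis-fluid systems under nonnegativity constraints}, arXiv:2611.39578 (2026).

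\bibitem{TZ} Tao, Q., Zhang, M., \textit{Exact controllability to nonnegative trajectory
for a chemotaxis system}, arXiv:2109.02305 (2021).

\bibitem{Wi} Winkler, M., \textit{Finite-time blow-up in the higher-dimensional
parabolic-parabolic Keller-Segel system}, J. Math. Pures Appl., 100 (2013), 748-767.

\end{thebibliography}
\end{document}
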